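# Prescribing the stretch factors of a free group automorphism and its inverse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thurston proved that the weak Perron numbers are exactly the growth rates of ergodic train track representatives of free group automorphisms, and also of postcritically finite interval maps. We sharpen both results. Any two Perron numbers are the stretch factors of an atoroidal fully irreducible outer automorphism and of its inverse, in every sufficiently large rank. It follows that any two weak Perron numbers greater than 1 are the expansion constants of an automorphism and its inverse, which settles a question of Thurston. We also show that the growth rates of topologically mixing postcritically finite interval maps are exactly the Perron numbers greater than $\sqrt2$.

## 1. Introduction

A real algebraic integer $\lambda>1$ is *Perron* if its other Galois conjugates have modulus less than $\lambda$. It is *weak Perron* if they have modulus at most $\lambda$.

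The *stretch factor*, or *expansion constant*, of $\phi\in\mathrm{Out}(F_r)$ is
$$\lambda(\phi)=\sup_{g\ne1}\ \limsup_{k\to\infty}|\phi^k(g)|^{1/k},$$
where $|\cdot|$ is cyclically reduced length. The class $\phi$ is *fully irreducible* if no positive power preserves the conjugacy class of a nontrivial proper free factor. It is *atoroidal* if no positive power preserves the conjugacy class of a nontrivial element. Following Thurston, we call a train track map *ergodic* if its transition matrix is irreducible.

### Previous results

Building on Lind [L], Thurston [T, Theorems 1.2 and 1.6] proved that the following are equivalent for $\lambda>1$:

- $\lambda$ is weak Perron;
- $\log\lambda$ is the entropy of a postcritically finite interval map;
- $\lambda$ is the expansion constant of an ergodic train track representative of a free group automorphism.

Dickmann, Domat, Hill, Kwak, Ospina, Patel and Rechkin [D+] corrected and completed the proof of the train track statement. Both theorems appear in this form in the recent survey [RZ]. Hillen, Loving and Wu [HLW] proved an analogue for end-periodic homeomorphisms.

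These results leave three questions, which to my knowledge have remained open.

1. **Pairs.** Which pairs $(\lambda(\phi),\lambda(\phi^{-1}))$ occur? Thurston sketched an answer for *bipositive* automorphisms [T, Theorem 1.8]. There both numbers must be algebraic units whose conjugates satisfy an annulus condition. He suggested that in general every pair of weak Perron numbers might occur. This is recorded as an open conjecture in [D+, §1].
2. **Full irreducibility.** Stretch factors of fully irreducible automorphisms are Perron. Does every Perron number occur? The examples in [T, D+] are not shown to be fully irreducible.
3. **Mixing.** Thurston obtains mixing interval maps for high powers of a given Perron number. He leaves the problem open for the number itself [T, §§4–5].

### New results

We answer all three questions.

**Theorem A.** *For real numbers $\lambda_+,\lambda_->1$ the following are equivalent.*

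1. *Both $\lambda_+$ and $\lambda_-$ are Perron.*
2. *For some $r\ge2$ there is a fully irreducible $\phi\in\mathrm{Out}(F_r)$ with $\lambda(\phi)=\lambda_+$ and $\lambda(\phi^{-1})=\lambda_-$.*
3. *For every sufficiently large $r$ there is an atoroidal fully irreducible $\phi\in\mathrm{Out}(F_r)$ with $\lambda(\phi)=\lambda_+$ and $\lambda(\phi^{-1})=\lambda_-$.*

The threshold for $r$ must depend on the pair. Indeed, Handel and Mosher [HM] bound $\log\lambda(\phi)/\log\lambda(\phi^{-1})$ in terms of $r$.

**Theorem B** (Thurston's conjecture on pairs). *Real numbers $\lambda_+,\lambda_->1$ are the expansion constants of ergodic train track representatives of some outer automorphism and of its inverse if and only if both are weak Perron.*

**Theorem C.** *The number $\log\lambda$ is the entropy of a topologically mixing postcritically finite interval map if and only if $\lambda$ is Perron and $\lambda>\sqrt2$. The map can be chosen piecewise linear with slopes $\pm\lambda$. It can also be chosen to be a polynomial self-map of $[0,1]$ with all critical points in $(0,1)$.*

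### Method

Our automorphisms shift an index, $x_i\mapsto x_{i+1}$, as in [T, §§6, 11]. For each $x$, one relation ties the top letter to the bottom letter. It can be solved for either letter, and this gives train tracks for both $\phi$ and $\phi^{-1}$ (§3).

A letter of level $i$ has length proportional to $\lambda_+^i$ in the first train track and to $\lambda_-^{-i}$ in the second. High levels therefore govern one stretch factor and low levels the other. The bottom letter creates a divisibility obstruction when $\lambda_+$ is not a unit. We remove it with one controlled cancellation (§4). Small cancellation theory then gives atoroidality, and full irreducibility follows from a criterion of Kapovich (§5). Theorem C is proved in §6.

### Terminology and quoted facts

A graph map $f:\Gamma\to\Gamma$ sends vertices to vertices and edges to nontrivial edge paths. It is a *train track map* if $f^k(e)$ is reduced for all edges $e$ and all $k\geq 1$.

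A *direction* at a vertex is an oriented edge starting there, and a *turn* is a pair of directions at one vertex. The map $Df$ sends a direction to the first edge of its image. A turn is *legal* if no iterate of $Df$ identifies its two directions. If every path $f(e)$ crosses only legal turns, then $f$ is a train track map.

A turn is *taken* if some $f^k(e)$ crosses it. For a train track map, $Df$ sends taken turns to taken turns. The *Whitehead graph* at a vertex has the directions as vertices and the taken turns as edges.

We use the following facts.

**(F1)** If $\phi$ has a train track representative with irreducible transition matrix, then $\lambda(\phi)$ is the spectral radius of that matrix [BH, §1]. Every fully irreducible $\phi$ has a train track representative with primitive transition matrix ([BH]; [K, Lemma 2.4]).

**(F2)** [K, Proposition 4.4] Let $r\ge3$ and let $\phi\in\mathrm{Out}(F_r)$ be atoroidal. Suppose $\phi$ has a train track representative whose vertices have valence at least 3, whose transition matrix is primitive, and whose Whitehead graphs are all connected. Then $\phi$ is fully irreducible.

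**(F3)** [GS] A group with a finite $C(7)$ presentation is word hyperbolic, and so contains no $\mathbb Z^2$. Here the relators are cyclically reduced and are closed under inversion and cyclic permutation. A *piece* is a common prefix of two distinct relators. Condition $C(7)$ says that no relator is a product of fewer than seven pieces.

**(F4)** A spectral radius greater than 1 of a nonnegative integer matrix is weak Perron, and it is Perron if the matrix is primitive. Every weak Perron number has a power that is Perron [L]. Powers of Perron numbers are Perron.

## 2. Digits

Let $\lambda$ be Perron. Let $E=\mathbb Q(\lambda)\otimes\mathbb R$ be the product of the real and complex places of $\mathbb Q(\lambda)$, with the maximum norm $\|\cdot\|$. The first coordinate $\mathrm{pr}:E\to\mathbb R$ corresponds to the inclusion $\mathbb Q(\lambda)\subset\mathbb R$. Put $\mathbf u=(1,0,\dots,0)$.

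We regard elements of $\mathbb Q(\lambda)$ both as real numbers and as vectors in $E$. In vector formulas, real coefficients act as scalars, and multiplication by the field element $\lambda$ is written $L$. Thus $L$ is diagonal and $L\mathbf u=\lambda\mathbf u$. The Perron property gives
$$\lambda^{-j}L^j\xi\longrightarrow \mathrm{pr}(\xi)\,\mathbf u\qquad(j\to\infty),\tag{1}$$
uniformly for $\xi$ in bounded sets.

The ring $\Lambda=\mathbb Z[\lambda]$ is a lattice in $E$. Fix $\rho$ such that every point of $E$ is within $\rho$ of $\Lambda$. For $B>0$ and $0<\theta<1$, define the set of *digits*
$$\mathcal D(B,\theta)=\{d\in\Lambda:\ \|d-B\mathbf u\|\le\theta B\}.$$
It is finite. As real numbers, its elements lie in $[(1-\theta)B,(1+\theta)B]$. For fixed $\theta$ and large $B$, it contains at least two elements of each coset of $2\Lambda$ in $\Lambda$.

The next lemma is a form of the cone argument of Lind and Thurston in which the number of summands is prescribed.

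**Lemma 1.** *Let $\gamma\in\Lambda$ and let $k\ge1$ be an integer. If $\|\gamma/k-B\mathbf u\|\le\theta B-2\rho$, then $\gamma$ is a sum of exactly $k$ digits.*

*Proof.* For $0\le j\le k$ choose $\gamma_j\in\Lambda$ within $\rho$ of $j\gamma/k$, with $\gamma_0=0$ and $\gamma_k=\gamma$. Each difference $\gamma_j-\gamma_{j-1}$ is within $2\rho$ of $\gamma/k$, so it is a digit. ∎

## 3. Automorphisms with train tracks in both directions

### The automorphism

Let $X$ be a finite set of at least two *names*, and let $\pi$ be a permutation of $X$ consisting of a single cycle. Fix integers $1\le m<n$. For each $x\in X$ fix integers $n_x^+,n_x^-\ge n$ with
$$|n_x^+-n_x^-|=1.$$
Introduce letters $x_i$ for $-n_x^-\le i\le n_x^+$. We say that $x_i^{\pm1}$ has *name* $x$ and *level* $i$.

For each $x$, let $w_x^+,w_x^-,U_x,V_x$ be words in letters whose levels satisfy $|i|<n$. Assume:

- **(W1)** $w_x^\pm$ has at least two letters and begins with $x_{\mp m}$.
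- **(W2)** $V_x$ is nonempty, and one of $U_x,U_x^{-1}$ has the form $W\,x_0x_0(\pi x)_0$ with $W$ nonempty.
- **(W3)** Apart from these four occurrences of the name $x$, the letters of the four words have pairwise distinct names, all different from $x$.

We omit the subscript $x$ when it is clear. Let $F$ be the group generated by all the letters, with one relation for each $x$:
$$(w^+)^{-1}\,x_{n^+}\,w^+=H_x,\qquad\text{where }H_x=U\,(w^-)^{-1}\,x_{-n^-}\,w^-\,V.\tag{2}$$
Each of $x_{n^+}$ and $x_{-n^-}$ occurs exactly once in this relation and in no other relation. Eliminating all top letters, or all bottom letters, shows that $F$ is free on each of the sets
$$\mathcal B^+=\{x_i:-n_x^-\le i<n_x^+\},\qquad \mathcal B^-=\{x_i:-n_x^-<i\le n_x^+\}.$$
Its rank is $\sum_x(n_x^++n_x^-)$. The bijection $\mathcal B^+\to\mathcal B^-$ given by $x_i\mapsto x_{i+1}$ defines $\Phi\in\mathrm{Aut}(F)$.

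**Symmetry.** Relation (2) is equivalent to
$$(w^-)^{-1}\,x_{-n^-}\,w^-=U^{-1}(w^+)^{-1}\,x_{n^+}\,w^+\,V^{-1}.$$
So if we negate all levels, exchange the superscripts $+$ and $-$, and invert $U$ and $V$, we obtain data of the same kind. These data define $\Phi^{-1}$. Everything proved in this section therefore applies to $\Phi^{-1}$ as well.

### The train track

Let $\Gamma$ have a central vertex $*$. For each $x_i\in\mathcal B^+$, attach an edge $p(x_i)$, the *stem*, from $*$ to a new vertex, the *tip*. Attach a loop $e(x_i)$ at that tip. Identify $\pi_1(\Gamma,*)$ with $F$ by
$$x_i=p(x_i)\,e(x_i)\,\overline{p(x_i)}.$$
All vertices have valence at least 3. For a word $W$ in $\mathcal B^+$, let $[W]$ be the reduced edge path representing it.

Define $f:\Gamma\to\Gamma$, fixing $*$, by
$$f(p(x_i))=p(x_{i+1}),\qquad f(e(x_i))=e(x_{i+1})\qquad(i<n_x^+-1),$$
$$f(p(x_{n^+-1}))=[w_x^+],\qquad f(e(x_{n^+-1}))=[H_x].$$
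In particular, the tip of $x_{n^+-1}$ goes to $*$. By (2), $f$ induces $\Phi$, so $f$ is a homotopy equivalence.

Consecutive letters of $w_x^+$ and of $H_x$ have different names, except in two subwords of $H_x$:
$$(x_0x_0)^{\pm1}\qquad\text{and}\qquad x_m^{-1}x_{-n^-}x_m.\tag{3}$$
Hence $[w_x^+]$ and $[H_x]$ are the concatenations of the paths of their letters, with just one cancellation. The segment $\overline{p(x_0)}\,p(x_0)$ is removed from the middle of $(x_0x_0)^{\pm1}$.

**Proposition 2.** *The map $f$ is a train track map. Its transition matrix is primitive and all its Whitehead graphs are connected.*

*Proof.* **Legality.** The directions at $*$ are the stems. The map $Df$ sends $p(x_i)$ to $p(x_{i+1})$, except that it sends $p(x_{n^+-1})$ to $p(x_{-m})$. So it preserves the name $x$ and adds 1 to the level modulo $q_x=n_x^++m$.

It follows that turns at $*$ between different names are legal. By (3), the only other turns at $*$ crossed by images of edges are the turns
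$$\{p(x_{-n^-}),\,p(x_m)\}.\tag{4}$$
The two levels in (4) differ by $n_x^-+m\equiv\pm1\pmod{q_x}$. Since $q_x>1$, these turns are legal too.

The three directions at a tip of name $x$ are carried bijectively to those at the tip of $x_{n^+-1}$. From there they go to the stems of the last letter of $w_x^+$, the first letter of $U_x$, and the last letter of $V_x$. These three letters have distinct names by (W1)–(W3). So every turn between distinct directions at a tip is legal, and $f$ is a train track map.

**Primitivity.** Every stem of name $x$ has an iterate that crosses $e(x_{-m})$. So every edge of name $x$ has an iterate that crosses $e(x_{n^+-1})$. The image of this last edge crosses both edges of $x_{-n^-}$, whose iterates run through all edges of name $x$. That image also crosses edges of name $\pi x$. Since $\pi$ is a single cycle, the matrix is irreducible.

The edge $e(x_{n^+-1})$ covers itself after $n^+$ steps, by way of $e(x_0)$. It also covers itself after $n^++n^-$ steps, by way of $e(x_{-n^-})$. These two numbers are coprime, so the matrix is primitive.

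**Whitehead graphs.** The path $[H_x]$ contains the full path $p\,e\,\bar p$ of the letter $x_{-n^-}$. Its iterates contain the corresponding path of every $x_i\in\mathcal B^+$. So at every tip the direction $\bar p$ is joined to both $e$ and $\bar e$.

At $*$, apply the iterates of $Df$ to the taken turn (4). The first direction runs through all stems of name $x$. The second stays in the set
$$\{p(x_j):-m\le j<n^+\},$$
which contains exactly one stem for each residue modulo $q_x$. Thus every stem $p(x_i)$ is joined to the member of this set with $j\equiv i+n^--n^+\pmod{q_x}$. Since $n^--n^+=\pm1$, all stems of name $x$ lie in one component. The taken turns $\{p(x_0),p((\pi x)_0)\}$ connect the different names. ∎

### The eigenvalue

Let $\lambda>1$ and $\alpha:X\to(0,\infty)$. For a word $W$, let $A(W)$ be the sum of $\lambda^i\alpha(y)$ over the letters $y_i^{\pm1}$ of $W$, counted with multiplicity.

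**Lemma 3.** *Suppose that for every $x\in X$*
$$\lambda^{n^+}\alpha(x)-2A(w^+)=A(H_x)-2\lambda^{-n^+}A(w^+).\tag{5}$$
*Then the transition matrix of $f$ has spectral radius $\lambda$.*

*Proof.* Assign lengths to the edges by
$$\ell(p(x_i))=\lambda^{i-n^+}A(w_x^+),\qquad \ell(e(x_i))=\lambda^i\alpha(x)-2\ell(p(x_i)).$$
Stems have positive length, and $\ell(e(x_i))=\lambda^i\ell(e(x_0))$. Equation (5) can be rewritten as
$$(\lambda^{n^+}-1)\,\ell(e(x_0))=A(H_x)-\alpha(x).$$
The right side is positive because $H_x$ contains $(x_0x_0)^{\pm1}$. So all lengths are positive.

The path of a letter $y_i$ has length $\lambda^i\alpha(y)$. Therefore
$$\ell([w_x^+])=A(w_x^+)=\lambda\,\ell(p(x_{n^+-1})).$$
Taking the single cancellation into account, and then using (5),
$$\ell([H_x])=A(H_x)-2\ell(p(x_0))=\lambda\,\ell(e(x_{n^+-1})).$$
All other edges are stretched by $\lambda$ by definition. So $\ell$ is a positive eigenvector with eigenvalue $\lambda$, and $\lambda$ is the spectral radius. ∎

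## 4. Solving the two length equations

Fix Perron numbers $\lambda_+$ and $\lambda_-$. Let $\mathcal D^\pm$ be the digit set $\mathcal D(B,\frac12)$ of $\lambda_\pm$, and put $\mathcal D=\mathcal D^+\times\mathcal D^-$. Each name $y$ will carry a *label* $(\alpha^+(y),\alpha^-(y))\in\mathcal D$.

For an integer $b$ with $m\le b<n$, we use words of the form
$$w^+=x_{-m}\,s^+,\qquad w^-=x_m\,s^-,\qquad U=v^+\,x_0x_0(\pi x)_0,\qquad V=v^-.\tag{6}$$
Here $s^\pm$ is a positive word in letters of level $\mp m$, and $v^\pm$ is a positive word in letters of level $\pm b$. We call the positions in $s^\pm$ and $v^\pm$ the *slots* of $x$. In this section we choose the number of slots and their labels. Names are put into the slots in §5.

Write $\lambda=\lambda_+$ and $\alpha=\alpha^+$. Let $\alpha(W)$ be the sum of the values of $\alpha$ over the letters of $W$, with no powers of $\lambda$. Then (5) becomes
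$$\lambda^{n^+}\alpha(x)=\lambda^b\alpha(v^+)+\lambda^{-b}\alpha(v^-)+S+\Delta,\tag{E+}$$
where
$$S=2\lambda^{-m}\alpha(w^+)+2\lambda^m\alpha(w^-)+2\alpha(x)+\alpha(\pi x),$$
$$\Delta=\lambda^{-n^-}\alpha(x)-2\lambda^{-n^+-m}\alpha(w^+).$$

Let (E−) be the corresponding equation for $\Phi^{-1}$. By the symmetry in §3, it is obtained from (E+) by taking $\lambda=\lambda_-$ and $\alpha=\alpha^-$ and exchanging the superscripts of $n^\pm$, $w^\pm$ and $v^\pm$.

**Proposition 4.** *There are integers $1\le m\le b<n$ and $M$, and a number $B$ with $\mathcal D\neq\emptyset$, with the following property. Let $x$ and $\pi x$ have any labels in $\mathcal D$, and let $n^\pm\in\{n,n+1,n+2\}$ satisfy $|n^+-n^-|=1$. Then one can choose lengths $|s^\pm|,|v^\pm|\ge25$, with total at most $M$, and labels in $\mathcal D$ for all slots, so that both* (E+) *and* (E−) *hold.*

*Proof.* **Step 1: constants and word lengths.** Let $\lambda$ be either Perron number. For $c\in\{\frac12,1\}$ and $\xi\in E$ with $\|\xi-\mathbf u\|\le\frac12$, put $\kappa=\lfloor c\lambda^j\mathrm{pr}(\xi)\rfloor$. By (1), we can fix $m>\max(\deg\lambda_+,\deg\lambda_-)$ such that, for both Perron numbers and all such $c$ and $\xi$,
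$$\kappa\ge25\quad\text{and}\quad\|cL^j\xi/\kappa-\mathbf u\|\le\tfrac18\qquad\text{whenever }j\ge m-1.\tag{7}$$

The word lengths will be
$$|s^\pm|=\Big\lfloor\tfrac12\,\lambda_\pm^{\,m+n^\pm-n^\mp}\,\alpha^\pm(x)/B\Big\rfloor,\qquad |v^\pm|=\Big\lfloor\lambda_\pm^{\,n^\pm-b}\,\alpha^\pm(x)/B\Big\rfloor.\tag{8}$$
We have $|s^\pm|\le\lambda_\pm^{m+1}$, and every digit has norm at most $3B/2$. So there is a constant $C$, depending only on $\lambda_+,\lambda_-$ and $m$, such that $\|S\|\le CB$ in both equations for every choice of labels.

Let $\lambda_{\min}$ and $\lambda_{\max}$ be the smaller and the larger of $\lambda_\pm$. Choose an integer $a\ge m$ with $\lfloor\lambda_{\min}^a/2\rfloor\ge16C$. Then choose an integer $b\ge m$ with $\lambda_{\min}^{2b}\ge2\lambda_{\max}^{a+2}$, and put $n=a+b$. Since $a\le n^\pm-b\le a+2$,
$$16C\le|v^\pm|\le\lambda_{\min}^{2b}.\tag{9}$$
All four lengths are at least 25, by (7) with $\xi=\alpha^\pm(x)/B$. Their sum is bounded by a number $M$ independent of $B$.

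Only $B$ remains to be chosen. Below, $O(1)$ denotes a quantity bounded independently of $B$ and of the labels.

Once the lengths (8) are fixed, (E+) involves only the first coordinates of the slot labels, and (E−) involves only the second coordinates. So the two equations can be solved separately. Our choices are symmetric, and it suffices to solve (E+). From now on $\lambda=\lambda_+$ and $\alpha=\alpha^+$.

**Step 2: making $\Delta$ a bounded element of $\Lambda$.** Give the slots of $s^-$ arbitrary digits.

The space $\Lambda/2\Lambda$ has dimension $\deg\lambda\le m-1$ over $\mathbb F_2$. Hence the maps $L^j$ with $j\ge m-1$ all have the same image on it. (Compare the Even Lemma of [D+].) Fix a set of coset representatives for $\Lambda/2\Lambda$. There is then a representative $\delta$ such that
$$\omega:=\tfrac12\big(L^{m+n^+-n^-}\alpha(x)-L^{m+n^+}\delta\big)\in\Lambda.$$
By (7) with $c=\frac12$, and because $\|\alpha(x)\|\le 3B/2$ and $|s^+|\ge25$,
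$$\Big\|\frac{\omega-\alpha(x)}{|s^+|}-B\mathbf u\Big\|\le\frac B8+\frac{3B}{50}+O(1).$$
For large $B$, Lemma 1 gives digits for the slots of $s^+$ whose sum is $\omega-\alpha(x)$. Then $\alpha(w^+)=\omega$, and substitution gives $\Delta=\delta$.

**Step 3: the slots of $v^\pm$.** The element $T=S+\Delta$ is now determined. It satisfies
$$T\in L^{-m}\Lambda,\qquad\|T\|\le CB+O(1).$$
Write $T=T'+T''$ in $E$, where $T'$ is supported on the places at which $\lambda$ has modulus less than 1, and $T''$ on the other places. Then $\|L^bT'\|\le\|T\|$ and $\|L^{-b}T''\|\le\|T\|$.

Put $k^\pm=|v^\pm|$ and define
$$\eta^+=L^{n^+-b}\alpha(x)-L^{-b}T''-\lambda^{-2b}k^-B\mathbf u,\qquad \eta^-=k^-B\mathbf u-L^bT'.$$
These vectors satisfy $L^b\eta^++L^{-b}\eta^-=L^{n^+}\alpha(x)-T$.

Choose $\gamma^+\in\Lambda$ within $\rho$ of $\eta^+$, and define $\gamma^-$ by
$$L^b\gamma^++L^{-b}\gamma^-=L^{n^+}\alpha(x)-T.\tag{10}$$
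Since $b\ge m$, we have $L^bT\in\Lambda$, and hence $\gamma^-\in\Lambda$. Also $\gamma^--\eta^-=L^{2b}(\eta^+-\gamma^+)=O(1)$. By (9), and by (7) with $c=1$,
$$\Big\|\frac{\gamma^+}{k^+}-B\mathbf u\Big\|\le\frac B8+\frac B{16}+\frac B{25}+O(1),\qquad \Big\|\frac{\gamma^-}{k^-}-B\mathbf u\Big\|\le\frac B{16}+O(1).$$
For large $B$, Lemma 1 gives digits for the slots of $v^\pm$ with $\alpha(v^\pm)=\gamma^\pm$. Equation (10) is then (E+).

All the bounds are uniform in the labels and in $n^\pm$. So one sufficiently large $B$ works in every case and for both equations. ∎

## 5. Proofs of Theorems A and B

### Proof of Theorem A

The implication 3 ⇒ 2 is trivial, and 2 ⇒ 1 follows from (F1) and (F4). We prove 1 ⇒ 3. Take the constants of Proposition 4.

**The rank.** The integers $2n+1$ and $2n+3$ are coprime. So every large $r$ can be written as
$$r=(2n+1)r_1+(2n+3)r_2,\qquad r_1,r_2\ge0.$$
Let $X$ have $N=r_1+r_2$ elements. Note that $N\to\infty$ as $r\to\infty$. Give $r_1$ names the pair $(n^+,n^-)=(n,n+1)$, and give the others the pair $(n+1,n+2)$. The group $F$ will then have rank $r$.

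Choose any cycle $\pi$ of length $N$ on $X$. Label the names so that each element of $\mathcal D$ is used at least $\lfloor N/|\mathcal D|\rfloor$ times. For each $x$, Proposition 4 prescribes at most $M$ slots and a label for each.

**Filling the slots.** We claim that for large $N$ each slot can be given a name with the prescribed label, in such a way that:

- **(a)** the names in the slots of $x$ are pairwise distinct and differ from $x$ and $\pi x$;
- **(b)** for $x\ne y$, at most two names occur both in slots of $x$ and in slots of $y$.

Fill the slots of each $x$ one at a time, independently for different $x$. At each step choose uniformly among the names that have the right label and respect (a). For large $N$ there are always at least $N/(2|\mathcal D|)$ choices.

Fix $x\neq y$ and condition on the filling for $y$. The probability that three specified slots of $x$ all receive names from the slots of $y$ is at most $(2|\mathcal D|M/N)^3$. So (b) fails with probability at most
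$$N^2M^3\,(2|\mathcal D|M/N)^3.$$
This is less than 1 for large $N$, which proves the claim.

By (a), the words (6) satisfy (W1)–(W3). Let $\phi$ be the outer class of the resulting automorphism $\Phi$. Apply Proposition 2, Lemma 3 and (F1) to $\Phi$ and to $\Phi^{-1}$. Since (E+) and (E−) hold for every $x$, we get
$$\lambda(\phi)=\lambda_+,\qquad\lambda(\phi^{-1})=\lambda_-.$$

**Atoroidality.** The mapping torus $G=F\rtimes_\Phi\mathbb Z$ is obtained from $F$ by adding a generator $t$ and the relations $tx_it^{-1}=x_{i+1}$ for $x_i\in\mathcal B^+$. Substituting $x_i=t^ixt^{-i}$ gives
$$G=\langle X,t\mid R_x\ (x\in X)\rangle,$$
where $R_x$ is the cyclic reduction of the word obtained from $(w^+)^{-1}x_{n^+}^{-1}w^+H_x$.

No two cyclically consecutive letters of $(w^+)^{-1}x_{n^+}^{-1}w^+H_x$ are mutually inverse. So the reduction only combines powers of $t$, and no letter of $X^{\pm1}$ cancels.

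Call a letter of $R_x^{\pm1}$ *marked* if it lies in $X^{\pm1}$ and comes from $v_x^+$. There are at least 25 marked letters. By (a), the name of each occurs exactly once in $R_x$.

Let $R$ be a cyclic permutation of $R_x^{\pm1}$, and let $R'\ne R$ be a cyclic permutation of $R_y^{\pm1}$. Consider a common prefix of $R$ and $R'$.

- If $y=x$, the prefix contains no marked letter. Indeed, the name, sign and position of a marked letter determine both the orientation and the cyclic permutation, and would force $R=R'$.
- If $y\ne x$, the prefix contains at most four marked letters of $R$. Indeed, the names in $R_y$ are $y$, $\pi y$ and those in the slots of $y$, and (b) applies.

So six pieces contain at most 24 marked letters, and the presentation satisfies $C(7)$. By (F3), $G$ contains no $\mathbb Z^2$.

If $\Phi^k(g)=hgh^{-1}$ with $g,h\in F$, $g\ne1$ and $k\ge1$, then $g$ and $h^{-1}t^k$ would generate a copy of $\mathbb Z^2$ in $G$. Hence $\phi$ is atoroidal. By Proposition 2 and (F2), it is fully irreducible. ∎

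### Proof of Theorem B

Necessity follows from (F4). Conversely, let $\lambda_\pm$ be weak Perron. By (F4) there is $k\geq 1$ such that $\lambda_+^k$ and $\lambda_-^k$ are both Perron. The construction above gives $\Phi\in\mathrm{Aut}(F)$ and train track maps $f^\pm:\Gamma^\pm\to\Gamma^\pm$ that fix the base points and induce $\Phi^{\pm1}$. Their transition matrices are primitive, with spectral radii $\lambda_\pm^k$.

Define an automorphism $\Psi$ of the free product of $k$ copies of $F$ as follows. For $j<k$ it sends copy $j$ identically to copy $j+1$. It sends copy $k$ to copy 1 by $\Phi$.

The same rule, with $f^+$ in place of $\Phi$, defines a representative of $\Psi$ on the wedge of $k$ copies of $\Gamma^+$. Every iterated image of an edge is a copy of some path $(f^+)^j(e)$, so this is a train track map. It permutes the copies cyclically, and its $k$th power is $f^+$ on each copy. So its transition matrix is irreducible, with spectral radius $\lambda_+$.

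The automorphism $\Psi^{-1}$ has the same form, with the order of the copies reversed and $\Phi^{-1}$ in place of $\Phi$. Using $f^-$ gives it an ergodic train track representative with expansion constant $\lambda_-$. ∎

## 6. Mixing interval maps: proof of Theorem C

A continuous, piecewise strictly monotone interval map is *postcritically finite* if its turning points and the endpoints of the interval have finite orbits. We use two standard entropy formulas (see [MS]). The entropy of a Markov map is the logarithm of the spectral radius of its transition matrix. The entropy of a map with slopes $\pm\lambda$, where $\lambda>1$, is $\log\lambda$.

### Necessity

The orbits of the turning points and endpoints cut the interval into a Markov partition. Every iterated image of a partition interval is a union of partition intervals. So topological mixing makes the transition matrix primitive.

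A transitive interval map has entropy at least $\frac12\log2$ [Bl]. Thus $\lambda\ge\sqrt2$, and $\lambda$ is Perron by (F4). Since $\sqrt2$ is not Perron, $\lambda>\sqrt2$.

### Construction

Let $\lambda>\sqrt2$ be Perron. We take a truncated tent map and replace its flat part by a row of small teeth. The matching of residues modulo 2 follows an idea in [T, §4].

Put $\theta=\frac12(1-2/\lambda^2)$, which is positive. Put $B=N\lambda^2$, where $N$ is a positive integer. Take $N$ so large that $\theta B>2\rho$ and that $\mathcal D=\mathcal D(B,\theta)$ contains at least two elements of each coset of $2\Lambda$.

List the digits as real numbers $z_1<\dots<z_l$. They lie in the interior of the interval
$$Z=[z_0,z_{l+1}]:=[2N,\ 2N(\lambda^2-1)]=[B-2\theta B,\ B+2\theta B],$$
whose endpoints belong to $2\Lambda$.

Let $k\ge2$ be even. Put $\tau_0=\tau_{l+1}=0$. For $1\le j\le l$, choose $\tau_j\in\mathcal D\setminus\{z_l\}$ with $\tau_j\equiv\lambda^{k+1}z_j\pmod{2\Lambda}$. This congruence also holds for $j=0$ and $j=l+1$. Therefore
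$$\gamma_j=\tfrac12\big(\lambda^{k+1}(z_{j+1}-z_j)+\tau_j-\tau_{j+1}\big)-z_l\in\Lambda\qquad(0\le j\le l).$$
Let $\kappa_j=\lfloor\gamma_j/B\rfloor$. As $k\to\infty$ we have $\kappa_j\to\infty$, and (1) gives $\gamma_j/\kappa_j\to B\mathbf u$ in $E$. By Lemma 1 we can fix $k$ so that every $\gamma_j$ is a sum of digits. Fix such a sum for each $j$.

Define a continuous function $g:Z\to[0,z_l]$ with slopes $\pm\lambda^{k+1}$. On $[z_j,z_{j+1}]$ it does the following, in order:

- it rises from $\tau_j$ to $z_l$ and falls to 0;
- for each summand $d$ of $\gamma_j$, it rises to $d$ and falls back to 0;
- it rises to $\tau_{j+1}$.

The total variation is $2z_l-\tau_j+\tau_{j+1}+2\gamma_j=\lambda^{k+1}(z_{j+1}-z_j)$, as the slopes require.

The graph of $g$ is a row of teeth, each rising from 0 to a height in $\mathcal D$ and returning to 0. Also $g(\mathcal D)\subset\mathcal D$. No digit is a turning point of $g$, because $0<\tau_j<z_l$ for $1\le j\le l$.

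Now define
$$f(y)=\begin{cases}-\lambda y,&y\le z_0,\\ -2N\lambda-\lambda^{-k}g(y),&y\in Z,\\ \lambda(y-2N\lambda^2),&y\ge z_{l+1}.\end{cases}$$
This map is continuous and has slopes $\pm\lambda$. Its turning points are those of $g$ in the interior of $Z$.

Put $c=2N\lambda+\lambda^{-k}z_l$ and $\varepsilon=\lambda^{2-k}z_l$, so that $0<\varepsilon<\lambda c$. Then
$$f([-c,0])=[0,\lambda c],\qquad f([0,2N\lambda^2])=[-c,0],\qquad f([0,\lambda c])=[-c,\varepsilon].\tag{11}$$
So $f$ maps $I=[-c,\lambda c]$ to itself, with entropy $\log\lambda$.

### Postcritical finiteness

For $y\in Z$, direct computation gives $f^3(y)=\lambda^{2-k}g(y)$. On $[0,2N]$ we have $f^2(y)=\lambda^2y$. Since $k$ is even and $0\le g<2N\lambda^2$, it follows that
$$f^{k+1}=g\quad\text{on }Z.$$
So $f^{k+1}$ sends every turning point into the finite set $\mathcal D\cup\{0\}$. This set is invariant under $f^{k+1}$ and contains no turning point. Hence every turning point has a finite orbit, and none is periodic.

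The endpoints of $I$ lie on the orbit of the peak of a tallest tooth. So $f|_I$ is postcritically finite.

### Mixing

Let $J\subset I$ be a nondegenerate interval. We first show that some iterate of $J$ contains 0. Suppose not. Then no iterate of $J$ contains a zero of $g$.

If an iterate $J'$ contains no turning point, then $|f(J')|=\lambda|J'|$. Otherwise $J'$ lies under a single tooth, so $|f(J')|\ge\lambda|J'|/2$. In that case $f(J')\subset[-c,0]$, and hence
$$|f^2(J')|\ge\tfrac12\lambda^2|J'|.$$
Since $\lambda^2>2$, the lengths of the iterates of $J$ are unbounded, which is impossible.

So some iterate of $J$ contains 0. That iterate or the next contains an interval $[0,\eta]$ with $\eta>0$. Because $f^2(y)=\lambda^2y$ on $[0,2N]$, some even iterate of $[0,\eta]$ contains $[0,2N\lambda^2]$.

By (11), all large even iterates of $[0,\eta]$ contain $[0,\lambda c]$, and all large odd iterates contain $[-c,\varepsilon]$. In particular, an odd iterate contains $[0,\varepsilon]$. Applying the same reasoning to $[0,\varepsilon]$ gives both inclusions with the parities exchanged. Hence $f^j(J)=I$ for all large $j$, and $f|_I$ is topologically mixing.

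### A polynomial model

The right-hand branch of $f$ has a fixed point $y_*$, and $y_*>\lambda c$ because $f(\lambda c)<\lambda c$. The interval $I'=[-y_*/\lambda,y_*]$ contains $I$ and is invariant. Both its endpoints map to $y_*$. Let $Q$ consist of these endpoints and the orbits of the turning points.

Since the slopes are $\pm\lambda$, every interval between consecutive points of $Q$ has an iterate containing a turning point. This is the expansiveness hypothesis of the realization theorem for real polynomials ([BMS, §§2, 4], based on [P]). That theorem gives:

- a real polynomial $P$ whose critical points are all real and simple;
- an increasing bijection from $Q$ to a set $Q'\subset\mathbb R$ that conjugates $f|_Q$ to $P|_{Q'}$ and takes the turning points of $f$ onto the critical points of $P$.

All critical points of $P$ are strictly preperiodic. So its filled Julia set equals its Julia set, and $P$ uniformly expands an orbifold metric there [M, §19]. The convex hull of $Q'$ is an invariant interval of finite length in this metric. It therefore has no nondegenerate subinterval on which all iterates of $P$ are monotone.

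Thus the iterated preimages of $Q'$ are dense in that interval. The iterated preimages of $Q$ are likewise dense in $I'$. Pulling back the bijection $Q\to Q'$ along corresponding monotone branches gives an increasing equivariant bijection between these two dense sets. It extends to a topological conjugacy.

Restrict $P$ to the image of $I$, and rescale that interval affinely to $[0,1]$. The result is a mixing postcritically finite polynomial with entropy $\log\lambda$ and all critical points in $(0,1)$. ∎
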